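\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\gtg}{\mathfrak g}
\newcommand{\hgtg}{\hat{\mathfrak g}}
\newcommand{\gth}{\mathfrak h}
\newcommand{\gtb}{\mathfrak b}
\newcommand{\gtn}{\mathfrak n}
\newcommand{\nc}{\mathbf C}
\newcommand{\nq}{\mathbf Q}
\newcommand{\nz}{\mathbf Z}
\newcommand{\nf}{\mathbf F}
\newcommand{\co}{\mathcal O}
\newcommand{\ck}{\mathcal K}
\newcommand{\ce}{\mathcal E}
\newcommand{\bc}{\mathbf c}
\newcommand{\ba}{\mathbf a}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ton}{T_{\mathrm{on}}}
\newcommand{\Tout}{T_{\mathrm{out}}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Annihilating ideals and two-sided cells]
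{Annihilating Ideals of Highest Weight Modules and Two-Sided Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the prime ideals of the universal affine vertex algebra at
every non-critical level, and show that inclusions between annihilating
ideals of simple modules with integral highest weights are given by the
two-sided Kazhdan-Lusztig order. In particular, we find which of these
modules are modules over the simple affine vertex algebra. This proves
the left cell parametrization conjectured by Shan, Yan and Zhao.
\end{abstract}

\maketitle

\section{introduction}

When are two simple modules over an affine Lie algebra annihilated by the
same fields? Frenkel and Malikov \cite{fm1} found the annihilating ideal
when the level is admissible and the highest weight is integral, regular
and dominant. We answer the question for all integral highest weights at
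all non-critical levels. We also show that the finitely many ideals so
obtained are all the prime ideals of the vertex operator algebra (VOA).

\subsection{Primitive ideals of a simple Lie algebra.}
The model for our results is the theory of primitive ideals of $U(\gtg)$,
$\gtg$ being a simple complex Lie algebra with Weyl group $W$. Fix a
dominant integral weight $\xi$. Three theorems describe the ideals having
the central character of $\xi$.

The first, see \cite{bg}, says that for regular $\xi$ the map
$I\mapsto IM_{\xi}$ identifies these ideals with the submodules of the
Verma module $M_{\xi}$. It compares two lattices but computes neither.

The second is Duflo's theorem \cite{duflo}: each prime ideal with this
central character is the annihilator of a simple highest weight module
$L_{x\cdot\xi}$, $x\in W$.

The third comes from the work of Joseph and Vogan \cite{jos,vog} together
with the Kazhdan-Lusztig character formula. If $x$ and $y$ are the longest
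in their cosets modulo the stabilizer of $\xi$, then
\begin{equation}
\label{classical}
\Ann L_{x\cdot\xi}\subset\Ann L_{y\cdot\xi}
\;\Longleftrightarrow\; x\leq_{L}y .
\end{equation}
Here and below the identity is the largest element in the Kazhdan-Lusztig
preorders.

\subsection{The affine case.}
For the affine algebra $\hgtg$ at level $k$, ideals are taken in the
vacuum VOA $V_{0}^{k}$, and $\Ann M$ consists of those $a\in V_{0}^{k}$
whose field $Y(a,z)$ vanishes on $M$. If $k+h^{\vee}\notin\nq_{\geq 0}$,
then $V_{0}^{k}$ is simple, see \cite{gk}. We leave the critical level
aside and assume throughout that
\[\kappa=k+h^{\vee}\in\nq_{>0}.\]

The first of the three theorems was carried over to $\hgtg$ in
\cite{fm1}, Theorem 5.3.1; see also \cite{fm2}. It states that if the
integral weights $0$ and $\lambda$ are both regular and dominant at level
$k$, then $I\mapsto IV_{\lambda}^{k}$ is an isomorphism from the ideal
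lattice of $V_{0}^{k}$ to the submodule lattice of the Weyl module
$V_{\lambda}^{k}$. Consequently, for such $\lambda$ the annihilator of the
simple module $L_{\lambda}^{k}$ is the maximal ideal.

We prove the second and the third, assuming neither regularity nor
dominance of either weight. An integral weight $\lambda$ of $\gtg$ can be
written as $w\cdot\xi$, where $\xi$ is dominant at level $k$ and $w$ lies
in the integral affine Weyl group $W_{k}$. Let $w(\lambda)$ be the longest
such $w$. Our main result, Theorem \ref{main}, asserts that
\begin{equation}
\label{affine}
\Ann L_{\lambda}^{k}\subset\Ann L_{\mu}^{k}
\;\Longleftrightarrow\; w(\lambda)\leq_{LR}w(\mu),
\end{equation}
and that every prime ideal of $V_{0}^{k}$ is one of these annihilators.
The prime ideals therefore form a finite poset, isomorphic to that of the
two-sided cells of $W_{k}$ lying below an explicit cell $\bc_{k}$. For
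$\gtg=\mathfrak{sl}_{n}$ and $\kappa=p/q$ in lowest terms, it is the poset
of partitions of $n$ with parts at most $p$.

Statement (\ref{affine}) differs from (\ref{classical}) in two ways: the
order is two-sided, and $\lambda,\mu$ may belong to different blocks. The
reason is that an affine annihilating ideal is respected by
Kazhdan-Lusztig tensoring, whereas tensoring with a finite dimensional
$\gtg$-module changes the annihilator.

Taking $\lambda=0$ in (\ref{affine}), we find all integral $\mu$ such that
$L_{\mu}^{k}$ is a module over the simple VOA $L_{0}^{k}$ (Theorem
\ref{simplevoa}). In each block they form either one left cell or the
empty set. The lattice isomorphism of \cite{fm1} also comes out of the
proof, together with its converse (Corollary \ref{lattice}).

The closest earlier results are the following. At admissible levels the
simple highest weight $L_{0}^{k}$-modules were classified by Arakawa
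\cite{ar}. At other levels they have been found in particular families,
see e.g.\ \cite{am}. Shan, Yan and Zhao (\cite{syz}, Conjecture 5.2.1)
predicted a parametrization by a left cell in the vacuum block, for simply
laced $\gtg$ and those integer levels which correspond to distinguished
nilpotent orbits; Jin \cite{jin} treats type $D$ at level $-1$. Theorem
\ref{simplevoa} gives this parametrization for all $\gtg$ and $\kappa$.
Generators of the maximal ideal of $V_{0}^{k}$ have recently been
determined by Jiang, Song and Wu \cite{jsw}; we do not need them. To our
recollection, related results on highest weight modules over simple affine
VOAs have been announced by Dhillon and F{\ae}rgeman, but we have seen no
written account.

For quantum groups, under the usual restrictions on the order of the root
of unity, thick tensor ideals of tilting modules were described by Ostrik
\cite{ost}, and prime tensor ideals by Coulembier, Etingof and Ostrik
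\cite{ceo}. At admissible levels our list of primes is the vertex algebra
counterpart of theirs. We borrow from \cite{ceo} a bound on
Kazhdan-Lusztig polynomials, and the idea of applying it to prime ideals.

The proof in \cite{fm1} rests on the rigidity of certain Weyl modules. At
a general positive level rigidity is a delicate matter, see \cite{my}, and
we avoid it. In sect.~\ref{symm} we replace Kazhdan-Lusztig tensoring by
the Euler characteristic of a Lie algebra homology, and obtain the
implication $\Leftarrow$ in (\ref{affine}). In sect.~\ref{transl} we
obtain the converse by moving ideals from one level to another.

Two things are not done here. We do not classify the non-radical ideals.
And although the annihilator of a simple module with a non-integral
highest weight is shown to be on our list, we do not say which member of
the list it is.

\section{preliminaries}

\subsection{ }
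\label{notation}
We fix notation and recall some standard facts; see \cite{dgk,rw,kum}.

$\gth\subset\gtg$ is a Cartan subalgebra, $\Delta_{+}$ the set of positive
roots, $\rho$ their half sum, $P$ the weight lattice, and $P^{+}$ the set
of highest weights of finite dimensional modules. Long roots have square
length 2.

$\Gamma=\gtg[t,t^{-1}]$, $\hgtg=\Gamma\oplus\nc K$, and
$x_{n}=x\otimes t^{n}$. The Iwahori subalgebra is
$\gtb=\gth\oplus\gtn\subset\gtg[t]$. For a $\gtb$-module $N$, $\Ind N$ is
the induced $\hgtg$-module of level $k$.

$\co_{k}$ is the category of $\gth$-semisimple modules of level $k$ that
are unions of finite dimensional $\gtb$-submodules on which $\gtn$ acts
nilpotently. It contains the Verma modules $M_{\lambda}^{k}$, their simple
quotients $L_{\lambda}^{k}$ ($\lambda\in\gth^{*}$), and the Weyl modules
$V_{\lambda}^{k}$ ($\lambda\in P^{+}$).

We let the degree derivation act as minus the semisimple part of the
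Sugawara operator $L_{0}$. Then $\co_{k}$ becomes a sum of blocks of the
Kac-Moody category $\co$, and $M_{\lambda}^{k}$ has highest weight
\[\hat\lambda=\lambda+k\Lambda_{0}
-\frac{(\lambda,\lambda+2\rho)}{2\kappa}\,\delta .\]
These weights form the quadric
$|\hat\lambda+\hat\rho|^{2}=|\rho|^{2}$, where
$\hat\rho=\rho+h^{\vee}\Lambda_{0}$. The shifted action of the Weyl group
$\hat W$ of $\hgtg$ preserves the quadric. It thus gives an action
$\lambda\mapsto w\cdot\lambda$ on $\gth^{*}$ by affine maps with linear
parts in $W$.

$W_{k}\subset\hat W$ is generated by the reflections in the real roots
$\beta$ with $\langle k\Lambda_{0},\beta^{\vee}\rangle\in\nz$. It
preserves $P$ and depends only on $k$ modulo $\nz$. It is an irreducible
affine Weyl group with finite part $W$. Its simple roots are those of
$\gtg$ and one more root $\beta_{0}\in\nz_{>0}\delta-\vartheta$, where
$\vartheta$ is the highest root or the highest short root. We write $S$
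for the set of its simple reflections, and $W_{k}^{+}$ for the set of $x$
that are shortest in $Wx$.

A weight $\xi\in P$ is {\em dominant} if
$\langle\hat\xi+\hat\rho,\beta^{\vee}\rangle\geq0$ for all simple roots
$\beta$ of $W_{k}$. Its stabilizer $W_{\xi}\subset W_{k}$ is then a finite
standard parabolic subgroup, with longest element $w_{\xi}$; the weight is
{\em regular} if $W_{\xi}=\{1\}$. Each $W_{k}$-orbit in $P$ contains one
dominant weight $\xi$ and defines a block $\co_{k}^{\xi}$. For $\lambda$
in this orbit, $w(\lambda)$ is the longest element such that
$w(\lambda)\cdot\xi=\lambda$. If $\lambda\in P^{+}$, then
$w(\lambda)\in W_{k}^{+}$.

$\ck$ is the $\nq$-vector space with basis $e^{\nu}$, $\nu\in\gth^{*}$, on
which $\hat W$ acts by $we^{\nu}=e^{w\cdot\nu}$. It contains
$\nq[P]=\oplus_{\xi}\ck_{\xi}$, where $\ck_{\xi}$ is spanned by the
$e^{\nu}$, $\nu\in W_{k}\cdot\xi$. If the character of $M\in\co_{k}$ is
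bounded by that of a Verma module, we write
$\ch M=\sum_{\nu}c_{\nu}(M)\ch M_{\nu}^{k}$ and define a functional on
$\ck$ by $[M](e^{\nu})=c_{\nu}(M)$. One has
$[M]=\sum_{\mu}[M:L_{\mu}^{k}]\,[L_{\mu}^{k}]$, the sum being finite on
each element of $\ck$.

For $\lambda\in P$, the module $L_{\lambda}^{k}$ has a projective cover
$Q_{\lambda}^{k}$ in $\co_{k}$, with a finite Verma flag. The classes
$p_{\lambda}=\sum_{\nu}(Q_{\lambda}^{k}:M_{\nu}^{k})e^{\nu}$ form a basis
of $\nq[P]$, and by BGG reciprocity
\begin{equation}
\label{dualbases}
[L_{\mu}^{k}](p_{\lambda})=\delta_{\lambda\mu}.
\end{equation}

\subsection{Cells.}
\label{cells}
Let $h_{x,y}(v)$ be the Kazhdan-Lusztig polynomials of $W_{k}$, normalized
as in \cite{so1}. The elements $C_{y}=\sum_{x}h_{x,y}(1)x$ form a basis of
$\nq W_{k}$ with non-negative structure constants \cite{lus1}. One has
$x\leq_{L}y$, $x\leq_{R}y$, $x\leq_{LR}y$ if and only if $C_{x}$ occurs in
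some product $C_{u}C_{y}$, $C_{y}C_{u}$, $C_{u}C_{y}C_{u'}$ respectively.

We have $C_{w_{\xi}}=\sum_{u\in W_{\xi}}u$. An element $x$ is the longest
in $xW_{\xi}$ if and only if $x\leq_{L}w_{\xi}$, and the corresponding
$C_{x}$ form a basis of $\nq W_{k}C_{w_{\xi}}$. The same holds with left
and right interchanged. If $x\leq_{R}y$ and $x\in W_{k}^{+}$, then
$y\in W_{k}^{+}$.

Let $\ba$ be Lusztig's function. We shall use the following results; see
\cite{lus1} and \cite{lus2}, Ch.~13--15 for the first three, and \cite{lx}
for the last.

(C1) There are finitely many two-sided cells.

(C2) If $x\leq_{LR}y$, then $\ba(x)\geq\ba(y)$, with equality if and only
if $x\sim_{LR}y$. If $x\leq_{L}y$ and $\ba(x)=\ba(y)$, then $x\sim_{L}y$.
Also, $\ba(w_{\xi})=\ell(w_{\xi})$.

(C3) Each $C_{x}$ occurs in a product $C_{x'}C_{x''}$ with
$x'\sim_{LR}x''\sim_{LR}x$.

(C4) Each two-sided cell meets $W_{k}^{+}$.

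For dominant $\xi$ there is an isomorphism of left $W_{k}$-modules
\[\iota_{\xi}:\ck_{\xi}\rightarrow\nq W_{k}C_{w_{\xi}},\qquad
e^{x\cdot\xi}\mapsto xC_{w_{\xi}}.\]
In view of (\ref{dualbases}), the character formula of Kashiwara and
Tanisaki (\cite{kt}, Theorem 1.1) is equivalent to
\begin{equation}
\label{ktformula}
\iota_{\xi}(p_{\lambda})=C_{w(\lambda)},\qquad\lambda\in W_{k}\cdot\xi .
\end{equation}

\subsection{Distances between weights.}

\begin{lemma}
\label{distance}
Let $\xi,\eta$ be dominant. If $x<u$ in the Bruhat order and
$x\notin W_{\xi}uW_{\eta}$, then $|x\cdot\eta-\xi|<|u\cdot\eta-\xi|$.
\end{lemma}

{\bf Proof.} Join $x$ to $u$ by a chain of steps $y<s_{\beta}y$, with
$\beta$ a positive root of $W_{k}$. For one such step put
$b(\nu)=\langle\hat\nu+\hat\rho,\beta^{\vee}\rangle$. Then $b(\xi)\geq0$,
and $b(y\cdot\eta)\geq0$ because $y^{-1}\beta>0$. A direct calculation
gives
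\[|s_{\beta}y\cdot\eta-\xi|^{2}-|y\cdot\eta-\xi|^{2}
=(\beta,\beta)\,b(\xi)\,b(y\cdot\eta)\geq0 .\]
If this vanishes, then $s_{\beta}$ fixes $\xi$ or $y\cdot\eta$, and the
step does not change the double coset. At least one step changes it.
$\qed$

\subsection{Ideals.}
Modules over the VOA $V_{0}^{k}$ are the same as smooth $\hgtg$-modules of
level $k$, and by the Sugawara construction its ideals are the same as its
$\hgtg$-submodules; see \cite{fz,ll}. Write
$Y(a,z)=\sum_{n}a_{(n)}z^{-n-1}$. For an ideal $I$ and a module $M$, let
$IM$ be the span of the vectors $a_{(n)}m$, $a\in I$, $m\in M$. It is the
smallest submodule such that $I$ annihilates the quotient. A proper ideal
$J$ is {\em prime} if, for ideals $I,I'$, the inclusion $II'\subset J$
implies $I\subset J$ or $I'\subset J$.

For a subset $D$ of a vertex algebra and a module $M$, put
\[M[D]=\{m\in M:\;Y(a,z)m=0\mbox{ for all }a\in D\}.\]
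The next lemma is well known, cf.\ \cite{ll}, \S4.5.

\begin{lemma}
\label{voa}
(i) $M[D]$ is a submodule. It does not change if $D$ is replaced by the
ideal which $D$ generates.

(ii) The annihilator of a simple module is prime.
\end{lemma}

{\bf Proof.} (i) If $Y(a,z)m=0$, then locality gives
$(z-w)^{n}Y(a,z)Y(b,w)m=0$ for large $n$. Multiplication by $z-w$ is
injective on $M((z))((w))$, so $M[D]$ is a submodule. Its annihilator is
an ideal containing $D$.

(ii) Let $L$ be simple, $b\notin\Ann L$, and $a_{(n)}b\in\Ann L$ for all
$n$. Choose $m$ with $Y(b,w)m\neq0$, and let $m'$ be the lowest non-zero
coefficient of this series. Weak associativity gives
$Y(a,z+w)Y(b,w)m=0$, whence $Y(a,z)m'=0$. By (i), $a\in\Ann L$. $\qed$

\section{two symmetries of an annihilating ideal}
\label{symm}

Fix an ideal $I\subset V_{0}^{k}$. Let $\ck(I)\subset\ck$ be the common
kernel of the functionals $[L_{\mu}^{k}]$ for all $\mu\in\gth^{*}$ with
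$IL_{\mu}^{k}=0$. By (\ref{dualbases}),
\begin{equation}
\label{defki}
\ck_{I}:=\ck(I)\cap\nq[P]
=\mathrm{span}\{p_{\lambda}:\;\lambda\in P,\;IL_{\lambda}^{k}\neq0\}.
\end{equation}
We shall prove that $\ck_{I}$ is stable under $W_{k}$ and under
multiplication by $\nq[P]^{W}$, the invariants of the unshifted action.

\subsection{Twisting.}
The first symmetry comes from Arkhipov's twisting functors, cf.\
\cite{as}.

\begin{proposition}
\label{twist}
$\ck(I)$ is stable under $\hat W$. Hence $\ck_{I}$ is stable under
$W_{k}$.
\end{proposition}

{\bf Proof.} Let $x\in\gtg$ be a root vector. By the commutator formula,
$(\ad x_{m})^{j}a_{(n)}$ is a linear combination of Fourier components of
the fields of the vectors $x_{i_{1}}\cdots x_{i_{j}}a$, where
$i_{1},\dots,i_{j}\geq0$. These vectors lie in $I$ if $a$ does. They
vanish for large $j$, since their degrees are bounded and their
$\gth$-weights are not.

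If a smooth module is twisted by the automorphism $\exp\ad x_{m}$, then
$Y(a,z)$ gets replaced by the finite sum $\exp(\ad x_{m})Y(a,z)$. Indeed,
this holds for the currents, and $\exp\ad x_{m}$ respects derivatives and
normally ordered products. So the twist of a module annihilated by $I$ is
annihilated by $I$.

Now let $\alpha$ be a simple root of $\hgtg$, with Chevalley generators
$e,f$ and reflection $s$. Let $L=L_{\mu}^{k}$ satisfy $IL=0$, and let
$L_{f}$ be its localization with respect to the powers of $f$. The weights
of $L_{f}$ differ from those of $L$ by multiples of $\alpha$, so $L_{f}$
is smooth. For $a\in I$ and $m\in L_{f}$ we have
\[f^{r}a_{(n)}m=\sum_{j}\binom{r}{j}\bigl((\ad f)^{j}a_{(n)}\bigr)
f^{r-j}m .\]
Only boundedly many $j$ contribute. For large $r$ the corresponding
vectors $f^{r-j}m$ lie in the image of $L$, and the sum is zero. Thus
$IL_{f}=0$.

Let $M'$ and $M''$ be the cokernel and the kernel of $L\rightarrow L_{f}$,
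twisted by $\exp(\ad e)\exp(-\ad f)\exp(\ad e)$. Both are annihilated by
$I$. The PBW theorem gives
\begin{equation}
\label{twistverma}
s\bigl(\ch(M_{\nu}^{k})_{f}-\ch M_{\nu}^{k}\bigr)=\ch M_{s\cdot\nu}^{k}.
\end{equation}
So $M'$ is a quotient of a module with the character of
$M_{s\cdot\mu}^{k}$. The module $M''$ is either zero or, when $f$ is
locally nilpotent on $L$, has the character of $L$.

The sum of the weight spaces of a highest weight module $M$ along a line
$\gamma+\nz\alpha$ is finitely generated over $\nc[f]$. Hence
$\dim(M_{f})_{\gamma}=\dim M_{\gamma-n\alpha}$ for large $n$. Such a line
meets the weights of only finitely many $M_{\nu}^{k}$ with
$\hat\nu\leq\hat\mu$: these $\hat\nu$ lie on finitely many lines parallel
to $\alpha$, and each line meets the quadric at most twice. We may
therefore sum (\ref{twistverma}) with the coefficients $c_{\nu}(L)$. The
result is
\[[L]\circ s=[M']-[M''].\]
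The right hand side vanishes on $\ck(I)$, because $I$ annihilates all
simple subquotients of $M'$ and $M''$. So $s\ck(I)\subset\ck(I)$. $\qed$

\subsection{A homological substitute for Kazhdan-Lusztig tensoring.}

\begin{proposition}
\label{fusion}
$\ck_{I}$ is stable under multiplication by $\nq[P]^{W}$.
\end{proposition}

Let $E$ be a finite dimensional $\gtg$-module, and let $\lambda,\mu\in P$
satisfy $IL_{\mu}^{k}=0$, $IL_{\lambda}^{k}\neq0$. Put $L=L_{\mu}^{k}$ and
$Q=Q_{\lambda}^{k}$. We have to show that
\begin{equation}
\label{goal}
[L](\ch E\cdot p_{\lambda})=0 .
\end{equation}
We shall write this number as an Euler characteristic, and then show that
all the homology groups vanish.

\subsubsection{The set-up}
\label{setup}
Let $L^{*}$ be the restricted dual of $L$ with the action
$x\phi=-\phi\circ x$; it is a lowest weight module of level $-k$. Let
$\Gamma$ act on $E$ by evaluation at $t=1$, and put $X=L^{*}\otimes E$.
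For an $\gth$-semisimple module $B$ of level $k$, consider the relative
Lie algebra homology
\[H_{i}(B)=H_{i}(\Gamma,\gth;X\otimes B).\]
For $i=0$ this is a space of coinvariants of the kind used in \cite{kl},
with modules placed at $\infty,1,0$. By the tensor identity and Shapiro's
lemma,
\begin{equation}
\label{shapiro}
H_{i}(\Ind N)=H_{i}(\gtb,\gth;X\otimes N).
\end{equation}

The minimal graded free resolution of $L^{*}$ over $U(\gtn)$ has terms
$U(\gtn)\otimes Z_{i}$, where $Z_{i}=H_{i}(\gtn,L^{*})$. By the standard
argument with the Casimir operator (\cite{kum}, \S3.2), every weight of
$Z_{i}$ has the form $-\hat\nu$. The weight spaces of
$\Lambda\gtn\otimes L^{*}$ are finite dimensional. So each $\gth$-weight
$-\nu$ has finite multiplicity in $\oplus_{i}Z_{i}$, and the alternating
sum of its multiplicities is $c_{\nu}(L)$.

Now (\ref{shapiro}) is the homology of a complex with terms
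$(Z_{i}\otimes E\otimes N)_{\gth}$, functorial in $N$. This has two
consequences.

(a) If $N$ is finitely generated over a polynomial ring $\nc[z]$ commuting
with $\gtb$, then each $H_{i}(\Ind N)$ is finitely generated over
$\nc[z]$.

(b) The space $\oplus_{i}H_{i}(M_{\nu}^{k})$ is finite dimensional, with
Euler characteristic $[L](\ch E\cdot e^{\nu})$. By additivity along a
Verma flag, the left hand side of (\ref{goal}) equals
$\sum_{i}(-1)^{i}\dim H_{i}(Q)$.

\subsubsection{Inserting the ideal at a moving point}
Choose a finite dimensional $\gtg[t]$-submodule $N_{1}\subset I$ and a
finite dimensional $\gtb$-submodule $N_{2}\subset Q$ so that $Y(a,z)m$ has
non-zero image in $L_{\lambda}^{k}((z))$ for some $a\in N_{1}$,
$m\in N_{2}$. This is possible since $IL_{\lambda}^{k}\neq0$.

Put $N=(N_{1}\otimes N_{2})[z]$. Let $g(t)\in\gtb$ act on $N$ as
$g(t+z)\otimes1+1\otimes g(t)$, and put $A=\Ind N$. By the commutator
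formula, the $\nc[z]$-linear map $a\otimes m\mapsto Y(a,z)m$ is a morphism
of $\gtb$-modules $N\rightarrow z^{-r}Q[[z]]$ for some $r$. It extends to
a $\nc[z]$-linear morphism of $\hgtg$-modules
\[\sum_{j\geq-r}\pi_{j}z^{j}:\;A\rightarrow z^{-r}Q[[z]],\qquad
\pi_{j}\in\Hom_{\hgtg}(A,Q).\]
Note that $\pi_{j}\circ z=\pi_{j-1}$, where $\pi_{j}=0$ for $j<-r$.

\begin{lemma}
\label{moving}
$H_{i}(\pi_{j})=0$ for all $i$ and $j$.
\end{lemma}

{\bf Proof.} Let $\nf=\nc(z)$ and
$\Gamma_{z}=\gtg\otimes\nf[t,t^{-1},(t-z)^{-1}]$. This Lie algebra over
$\nf$ acts on
\[U=\nf\otimes L^{*}\otimes E\otimes V_{0}^{k}\otimes Q\]
through the expansion at $t=\infty$, the value at $t=1$, and the
expansions at $t=z$ and $t=0$ respectively. The central terms cancel by
the residue theorem. Replacing $V_{0}^{k}$ by $I$ we get a submodule
$U_{I}$. Write $\mathcal H_{i}(U)$ and $\mathcal H_{i}(U_{I})$ for the
homology of $\Gamma_{z}$ relative to $\nf\otimes\gth$.

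The subalgebra $\nf\otimes\Gamma\subset\Gamma_{z}$ has the complement
$\gtg\otimes(t-z)^{-1}\nf[(t-z)^{-1}]$. Over the enveloping algebra of
this complement, $\nf\otimes V_{0}^{k}$ is freely generated by the vacuum.
Therefore $U$ is induced from the $\nf\otimes\Gamma$-module
$\nf\otimes X\otimes Q$, and insertion of the vacuum is an isomorphism
\begin{equation}
\label{vacuum}
\nf\otimes H_{i}(Q)\stackrel{\sim}{\rightarrow}\mathcal H_{i}(U).
\end{equation}

For $g\in\Gamma_{z}$ denote by $g^{0}\in\Gamma((z))$ and
$g^{\infty}\in\Gamma((z^{-1}))$ its expansions at $z=0$ and at $z=\infty$.
Both maps are Lie algebra homomorphisms. If $g=x\otimes t^{m}(t-z)^{n}$,
then $g^{0}$ is also the expansion of $g$ at $t=\infty$, and $g^{\infty}$
is its expansion at $t=0$. For such $g$ the Jacobi identity for modules
over a VOA reads
\begin{equation}
\label{jacobi}
g^{0}\,Y(a,z)-Y(a,z)\,g^{\infty}=Y(ga,z),
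\end{equation}
where $g$ acts on $a$ through its expansion at $t=z$. Define $\nf$-linear
maps
\[\epsilon_{0}:U\rightarrow(X\otimes Q)((z)),\qquad
\phi\otimes e\otimes a\otimes m\mapsto\phi\otimes e\otimes Y(a,z)m,\]
\[\epsilon_{\infty}:U\rightarrow(X\otimes Q)((z^{-1})),\qquad
\phi\otimes e\otimes a\otimes m\mapsto
(\phi\circ Y(a,z))\otimes e\otimes m.\]
By (\ref{jacobi}), $\epsilon_{0}\circ g=g^{0}\circ\epsilon_{0}$ and
$\epsilon_{\infty}\circ g=g^{\infty}\circ\epsilon_{\infty}$. We thus get
morphisms of the standard complexes, and hence maps
\[\epsilon_{0}:\mathcal H_{i}(U)\rightarrow H_{i}(Q)((z)),\qquad
\epsilon_{\infty}:\mathcal H_{i}(U)\rightarrow H_{i}(Q)((z^{-1})).\]

The composition of (\ref{vacuum}) with $\epsilon_{\infty}$ is the
expansion of rational functions at infinity. So $\epsilon_{\infty}$ is
injective on $\mathcal H_{i}(U)$. But $\epsilon_{\infty}(U_{I})=0$,
because $IL=0$. It follows that the map
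$\mathcal H_{i}(U_{I})\rightarrow\mathcal H_{i}(U)$ is zero.

Finally, the inclusions $\gtb\subset\Gamma_{z}$ and
$X\otimes N\subset U_{I}$ are compatible. By (\ref{shapiro}) they give the
first arrow in
\[H_{i}(A)\rightarrow\mathcal H_{i}(U_{I})\rightarrow\mathcal H_{i}(U)
\stackrel{\epsilon_{0}}{\rightarrow}H_{i}(Q)((z)).\]
The composition is $\sum_{j}H_{i}(\pi_{j})z^{j}$, and the middle arrow is
zero. $\qed$

\subsubsection{Proof of Proposition \ref{fusion}}
By \ref{setup}(b) it is enough to prove that $H_{i}(Q)=0$ for all $i$.

Let $\tau:Q\rightarrow L_{\lambda}^{k}$ be the projection. By the choice
of $N_{1},N_{2}$ there is a least $j$ with $\tau\pi_{j}\neq0$. The map
$\tau\pi_{j}$ is surjective and vanishes on $zA$. The modules
$A/z^{n}A=\Ind(N/z^{n}N)$ belong to $\co_{k}$, since $N/z^{n}N$ has a
finite filtration with quotients $N_{1}\otimes N_{2}$. As $Q$ is
projective, we can choose successively morphisms
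\[\sigma_{n}:Q\rightarrow A/z^{n}A,\qquad n\geq1,\]
such that $\tau\pi_{j}\sigma_{1}=\tau$ and $\sigma_{n+1}$ lifts
$\sigma_{n}$. Fix $n>j+r$. Then $\pi_{j}$ factors through $A/z^{n}A$, and
$u=\pi_{j}\sigma_{n}$ is an endomorphism of $Q$ with $\tau u=\tau$. Since
$Q$ is a projective cover, $u$ is invertible.

Let $h\in H_{i}(Q)$, and put $h_{m}=H_{i}(\sigma_{m})h$. Let
$\partial_{m}$ be the connecting homomorphism of
\[0\rightarrow A\stackrel{z^{m}}{\rightarrow}A\rightarrow A/z^{m}A
\rightarrow0 .\]
The element $\partial_{m}h_{m}\in H_{i-1}(A)$ is killed by $z^{m}$, and
$\partial_{n}h_{n}=z^{m-n}\partial_{m}h_{m}$ for all $m\geq n$. By
\ref{setup}(a), a single power of $z$ kills all the $z$-torsion of
$H_{i-1}(A)$. Hence $\partial_{n}h_{n}=0$, and $h_{n}$ comes from
$H_{i}(A)$. Lemma \ref{moving} now gives $H_{i}(u)h=0$, so $h=0$. $\qed$

\subsection{From the two symmetries to cells.}
The induction on distance below is modelled on the classification of
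projective functors in \cite{bg}; compare also \cite{ost}.

\begin{proposition}
\label{sufficiency}
If $\lambda,\mu\in P$ and $w(\lambda)\leq_{LR}w(\mu)$, then
$\Ann L_{\lambda}^{k}\subset\Ann L_{\mu}^{k}$.
\end{proposition}

{\bf Proof.} Let $\xi,\eta$ be the dominant weights in the orbits of
$\mu,\lambda$ respectively. Let $D$ be the set of $u\in W_{k}$ that are
longest in $W_{\xi}uW_{\eta}$. For $u\in D$ define a $W_{k}$-linear map
$R_{u}:\ck_{\xi}\rightarrow\ck_{\eta}$ by
\[\iota_{\eta}(R_{u}b)=|W_{\xi}|^{-1}\,\iota_{\xi}(b)\,C_{u}.\]
By (\ref{ktformula}), $R_{u}e^{\xi}=p_{u\cdot\eta}$, and the matrix of
$R_{u}$ in the bases $\{p_{\nu}\}$ is non-negative. We claim that for any
ideal $I$
\begin{equation}
\label{rstable}
R_{u}(\ck_{I}\cap\ck_{\xi})\subset\ck_{I}.
\end{equation}

We use induction on $d(u)=|u\cdot\eta-\xi|$, which takes a discrete set of
values. Let $o_{u}$ be the sum of the $e^{\nu}$ over the $W_{\xi}$-orbit
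of $u\cdot\eta$. By (\ref{ktformula}), $p_{u\cdot\eta}-o_{u}$ is a linear
combination of the $o_{y}$ with $y\in D$, $y<u$. It is therefore also a
combination of the $p_{y\cdot\eta}$ with such $y$, and for these
$d(y)<d(u)$ by Lemma \ref{distance}.

Let $\chi\in\nq[P]^{W}$ be the sum of the $e^{\gamma}$ over the unshifted
$W$-orbit of $u\cdot\eta-\xi$. Let $R:\ck_{\xi}\rightarrow\ck_{\eta}$ be
multiplication by $\chi$ followed by the projection on $\ck_{\eta}$. This
map is $W_{k}$-linear, and it sends $\ck_{I}\cap\ck_{\xi}$ to $\ck_{I}$ by
Proposition \ref{fusion} and (\ref{defki}). We have
$Re^{\xi}=\sum_{y\in D'}o_{y}$ for a finite set $D'\subset D$ which
contains $u$ and on which $d$ is constant. Since $e^{\xi}$ generates
$\ck_{\xi}$, the difference
\[R-\sum_{y\in D'}R_{y}\]
is a linear combination of the $R_{y}$ with $d(y)<d(u)$. By induction,
$\sum_{y\in D'}R_{y}$ sends $\ck_{I}\cap\ck_{\xi}$ to $\ck_{I}$. The
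summands have non-negative matrices, and $\ck_{I}$ is spanned by a part of
the basis. So each summand has the same property. This proves
(\ref{rstable}).

Suppose now that $IL_{\mu}^{k}\neq0$, that is, $p_{\mu}\in\ck_{I}$. There
are $x,y,y'$ such that $C_{x}$ occurs in $C_{y}C_{w(\mu)}$ and
$C_{w(\lambda)}$ occurs in $C_{x}C_{y'}$. Then $x$ is the longest in
$xW_{\xi}$, and $p_{x\cdot\xi}$ occurs in $C_{y}p_{\mu}$. By Proposition
\ref{twist}, $p_{x\cdot\xi}\in\ck_{I}$.

Next, $C_{x}C_{w_{\xi}}=|W_{\xi}|C_{x}$ and
$C_{w(\lambda)}C_{w_{\eta}}=|W_{\eta}|C_{w(\lambda)}$. By positivity,
$C_{w(\lambda)}$ occurs in $C_{x}(C_{w_{\xi}}C_{y'}C_{w_{\eta}})$. The
product in brackets is a combination of the $C_{u}$, $u\in D$. Hence
$p_{\lambda}$ occurs in some $R_{u}p_{x\cdot\xi}$, and by (\ref{rstable})
$IL_{\lambda}^{k}\neq0$. For $I=\Ann L_{\lambda}^{k}$ this is absurd, so
this ideal annihilates $L_{\mu}^{k}$. $\qed$

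\section{translation functors and the change of level}
\label{transl}

\subsection{Definition.}
Let $k'=k+l$, where $l$ is a positive integer and $0$ is regular dominant
at level $k'$. Let $\xi\in P$ be dominant at level $k$. The weight
$k'\Lambda_{0}-\hat\xi$ is integral of level $l$, so it is an extremal
weight of a simple integrable highest weight module $\ce$. Define
\[\Tout:\co_{k}^{\xi}\rightarrow\co_{k'}^{0}\]
by letting $\Tout N$ be the component of the Kac-Moody module
$N\otimes\ce$ in the block of $k'\Lambda_{0}$. For $x\in W_{k}=W_{k'}$ we
abbreviate $M_{x\cdot0}^{k'}$, $L_{x\cdot0}^{k'}$, $Q_{x\cdot0}^{k'}$ to
$M(x)$, $L(x)$, $Q(x)$. The following is due to Fiebig; see \cite{f1} and
the summary in \cite{f2}, \S2.5.

\begin{theorem}
\label{fiebig}
$\Tout$ has a two-sided adjoint $\Ton$. Both functors are exact and
preserve finitely generated projectives. One has
$\Ton M(x)=M_{x\cdot\xi}^{k}$, and $\Tout M_{x\cdot\xi}^{k}$ has a Verma
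flag with quotients $M(xu)$, $u\in W_{\xi}$, each occurring once. If $\xi$
is regular, the two functors are mutually inverse equivalences.
\end{theorem}

In {\em loc.\ cit.} this is stated for modules with a finite Verma flag.
Each of our blocks is the category of modules over its finitely generated
projectives. So the functors extend to the whole blocks as functors
preserving colimits, and the adjunction morphisms extend with them. The
extensions are biadjoint, hence exact. That of $\Tout$ is still given by
the formula above, because the formula preserves colimits.

By (\ref{ktformula}), the projective module $\Tout Q_{\lambda}^{k}$ has
the same class as $Q(w(\lambda))$, and so is isomorphic to it. By
adjunction,
\begin{equation}
\label{onsimples}
\Ton L(x)=
\begin{cases}
L_{x\cdot\xi}^{k}&\mbox{if $x$ is the longest in $xW_{\xi}$},\\
0&\mbox{otherwise.}
\end{cases}
\end{equation}

\subsection{Translation of ideals.}
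The diagonal action of $\hgtg$ gives a morphism of vertex algebras
$V_{0}^{k'}\rightarrow V_{0}^{k}\otimes L_{0}^{l}$. Let
$I\subset V_{0}^{k'}$ be an ideal. Since $L_{0}^{l}$ is a simple
$\hgtg$-module with scalar endomorphisms, the ideal generated by the image
of $I$ has the form
\[I^{\flat}\otimes L_{0}^{l}\]
for an ideal $I^{\flat}\subset V_{0}^{k}$. Note that $I^{\flat}$ does not
depend on $\xi$.

\begin{lemma}
\label{flat}
Let $N\in\co_{k}^{\xi}$ and $M\in\co_{k'}^{0}$.

(i) If $I^{\flat}N=0$, then $I\,\Tout N=0$.

(ii) If $IM=0$, then $I^{\flat}\,\Ton M=0$.

(iii) For any $\lambda\in P$, $I^{\flat}L_{\lambda}^{k}=0$ if and only if
$IL(w(\lambda))=0$.
\end{lemma}

{\bf Proof.} By \cite{fz}, $\ce$ is a module over $L_{0}^{l}$. Apply Lemma
\ref{voa}(i) to the $V_{0}^{k}\otimes L_{0}^{l}$-module $N\otimes\ce$. The
image of $I$ and the subspace $I^{\flat}\otimes1$ generate the same ideal,
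so
\[(N\otimes\ce)[I]=N[I^{\flat}]\otimes\ce .\]
This gives (i).

For (ii), take $N=\Ton M$. The image of the adjunction morphism
$M\rightarrow\Tout N$ is annihilated by $I$, and so lies in
$\Tout(N[I^{\flat}])$. By adjunction, the identity of $N$ factors through
$N[I^{\flat}]$.

Part (iii) follows from (i) and (ii), since
$\Ton L(w(\lambda))=L_{\lambda}^{k}$ and, by adjunction, $L(w(\lambda))$
embeds in $\Tout L_{\lambda}^{k}$. $\qed$

\subsection{Crossing the walls.}
\label{walls}
If $k''\in k+\nz$ is large enough, then $0$ is regular dominant at level
$k''$, and for each $s\in S$ there is a dominant weight at level $k''$
with stabilizer $\{1,s\}$. Indeed, write
$\vartheta^{\vee}=\sum m_{i}\alpha_{i}^{\vee}$, where the $\alpha_{i}$ are
the simple roots of $\gtg$; the $m_{i}$ are positive integers with
greatest common divisor 1. For $\xi\in P$ the values of $\hat\xi+\hat\rho$
on the simple coroots of $W_{k}$ are arbitrary integers $n_{i}$, together
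with $n_{0}=n-\sum m_{i}n_{i}$. Here
$n=\langle(k''+h^{\vee})\Lambda_{0},\beta_{0}^{\vee}\rangle$ is an integer
that tends to infinity with $k''$. For large $n$, any one of these values
can be made zero while the others are positive.

{\em From now on we fix such a $k''\geq k$ and put $k'=k''+1$.}

For $s\in S$ let $\Theta_{s}=\Tout\Ton$ be the endofunctor of
$\co_{k'}^{0}$ defined by a weight of level $k''$ with stabilizer
$\{1,s\}$. It is exact and self-adjoint, and it multiplies the classes of
projectives on the right by $C_{s}$. Let $\Theta$ be any composition of
such functors, and $\Theta^{*}$ its adjoint, the composition in the
reverse order. We have two properties.

(A) $\Ann M\subset\Ann\Theta M$. This follows from Lemma
\ref{flat}(i),(ii) for the levels $k''$ and $k'$.

(B) If $L(y)$ is a subquotient of $\Theta L(x)$, then $x\leq_{R}y$.
Indeed, $\Hom(\Theta^{*}Q(y),L(x))\neq0$, so $C_{x}$ occurs in a product
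$C_{y}C_{s_{1}}\cdots C_{s_{n}}$.

\begin{lemma}
\label{embedding}
Let $x\in W_{k}^{+}$ and $J=\Ann L(x)$. There is a composition $\Theta$
such that $V_{0}^{k'}/J$ embeds in $\Theta^{*}L(x)$ and $L(x)$ is a
quotient of $\Theta(V_{0}^{k'}/J)$.
\end{lemma}

{\bf Proof.} Take $\Theta=\Theta_{s_{n}}\cdots\Theta_{s_{1}}$, where
$x=s_{1}\cdots s_{n}$ is a reduced expression. The module $M(1)$ is
projective, and $Q(x)$ is a summand of $\Theta M(1)$. So there is a
non-zero morphism $M(1)\rightarrow\Theta^{*}L(x)$.

The kernel of $M(1)\rightarrow V_{0}^{k'}$ is the sum of the submodules
$M(s)$, $s\in S\cap W$. By (B), every simple subquotient $L(y)$ of
$\Theta^{*}L(x)$ has $y\in W_{k}^{+}$. Our morphism therefore kills these
$M(s)$, and gives an embedding
$V_{0}^{k'}/I\rightarrow\Theta^{*}L(x)$ for a proper ideal $I$. The
adjoint morphism $\Theta(V_{0}^{k'}/I)\rightarrow L(x)$ is non-zero, hence
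surjective. By (A), the embedding shows that $J\subset I$ and the
surjection shows that $I\subset J$. $\qed$

\begin{proposition}
\label{necessity}
If $\lambda,\mu\in P$ and $\Ann L_{\lambda}^{k}\subset\Ann L_{\mu}^{k}$,
then $w(\lambda)\leq_{LR}w(\mu)$.
\end{proposition}

{\bf Proof.} Let $J=\Ann L(w(\lambda))$. By Lemma \ref{flat}(iii),
$J^{\flat}$ annihilates $L_{\lambda}^{k}$, and hence $L_{\mu}^{k}$. By the
same lemma, $J$ annihilates $L(w(\mu))$.

Using (C4), choose $x,y\in W_{k}^{+}$ in the two-sided cells of
$w(\lambda),w(\mu)$ respectively. Proposition \ref{sufficiency} at level
$k'$ gives $J=\Ann L(x)\subset\Ann L(y)$. Let $\Theta_{x},\Theta_{y}$ be
the compositions given by Lemma \ref{embedding} for $x,y$. Then $L(y)$ is
a quotient of $\Theta_{y}(V_{0}^{k'}/J)$, which is a submodule of
$\Theta_{y}\Theta_{x}^{*}L(x)$. By (B), $x\leq_{R}y$. $\qed$

\subsection{Loewy length of Weyl modules.}
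Duflo's argument requires a simple submodule in a prime quotient. We
cannot appeal to finite length here, and use a grading instead. Two known
results are needed.

(G1) The spaces $\Hom(Q(y),Q(x))$ have gradings, compatible with
composition, whose Poincar\'e polynomials are $\sum_{u}h_{u,x}h_{u,y}$.
Indeed, by \cite{f2,f3} these spaces are obtained from the spaces of
morphisms between indecomposable Soergel bimodules by specializing the
polynomial ring at zero. Their graded dimensions are given by Soergel's
formula \cite{so2} and by \cite{ew}. In particular, all degrees are
non-negative, and the part of degree zero is spanned by the identity maps.

(G2) For $x,y\in W_{k}^{+}$, the antispherical polynomial
\[n_{x,y}=\sum_{u\in W}(-v)^{\ell(u)}h_{ux,y}\]
of \cite{so1}, \S3 has degree at most $|\Delta_{+}|$. This is \cite{ceo},
Theorem 4.4.3.

\begin{proposition}
\label{loewy}
Each Weyl module $V_{\lambda}^{k}$ has a filtration with at most
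$|\Delta_{+}|+1$ quotients, all of them semisimple.
\end{proposition}

{\bf Proof.} We first work at level $k'$, regarding the objects of
$\co_{k'}^{0}$ as modules over the graded algebra of (G1). Enumerate
$W_{k}$ as $u_{1},u_{2},\dots$ compatibly with the Bruhat order. The sum
of the images of all morphisms from $Q(u_{1}),\dots,Q(u_{j})$ to $Q(x)$ is
a graded submodule. These submodules form a filtration whose $j$-th
quotient is a direct sum of copies of $M(u_{j})$. The last non-zero
quotient gives a grading on $M(x)$. Since Verma modules have only scalar
endomorphisms, every quotient is then a sum of shifted graded Verma
modules.

Let $b_{u,x}$ be the graded multiplicity of $M(u)$ in $Q(x)$, and
$d_{u,y}$ that of $L(y)$ in $M(u)$. Both matrices are unitriangular, and
\[\sum_{u}b_{u,x}d_{u,y}=\sum_{u}h_{u,x}h_{u,y}.\]
Such a triangular factorization is unique, so $d_{u,y}=h_{u,y}$.

Let $x\in W_{k}^{+}$. Inducing the BGG resolution of a finite dimensional
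$\gtg$-module, we get a resolution of $V_{x\cdot0}^{k'}$ whose $i$-th term
is the sum of the $M(ux)$ with $u\in W$, $\ell(u)=i$. All components of
the differential are homogeneous of degree one, because
$h_{y,y'}\in\{0,v\}$ when $\ell(y')=\ell(y)+1$. Hence $V_{x\cdot0}^{k'}$
is graded. Its simple subquotients $L(y)$ have $y\in W_{k}^{+}$, and their
graded multiplicities are $n_{x,y}$. By (G2) the module lives in degrees
$0,\dots,|\Delta_{+}|$. By (G1) the filtration by degree has semisimple
quotients.

Now let $\lambda\in P^{+}$ and $x=w(\lambda)$. For $s\in S\cap W$ there is
no non-zero morphism from $\Ton M(sx)=M_{s\cdot\lambda}^{k}$ to
$V_{\lambda}^{k}$, since the latter is locally finite over $\gtg$. So the
surjection $\Ton M(x)=M_{\lambda}^{k}\rightarrow V_{\lambda}^{k}$ factors
through $\Ton V_{x\cdot0}^{k'}$. The functor $\Ton$ is exact, commutes
with direct sums and, by (\ref{onsimples}), preserves semisimplicity.
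$\qed$

\section{prime ideals of the vacuum vertex algebra}

\subsection{ }
Let $\xi_{0}$ be the dominant weight in $W_{k}\cdot0$, and let $\bc_{k}$
be the two-sided cell of $w_{\xi_{0}}$. We can now prove our main result.

\begin{theorem}
\label{main}
Let $\gtg$ be any simple Lie algebra and $k+h^{\vee}$ any positive
rational number.

(i) For $\lambda,\mu\in P$, one has
$\Ann L_{\lambda}^{k}\subset\Ann L_{\mu}^{k}$ if and only if
$w(\lambda)\leq_{LR}w(\mu)$.

(ii) Every prime ideal of $V_{0}^{k}$ equals $\Ann L_{\lambda}^{k}$ for
some $\lambda\in P^{+}\cap W_{k}\cdot0$. In particular, this applies to
the annihilator of any simple smooth module of level $k$.

(iii) The rule $J_{\bc}=\Ann L_{\lambda}^{k}$ for $w(\lambda)\in\bc$
defines an isomorphism of finite posets
\[\{\mbox{two-sided cells }\bc\leq_{LR}\bc_{k}\}
\stackrel{\sim}{\rightarrow}
\{\mbox{prime ideals of }V_{0}^{k}\},\qquad\bc\mapsto J_{\bc}.\]
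\end{theorem}

{\bf Proof.} Part (i) is the union of Propositions \ref{sufficiency} and
\ref{necessity}.

(ii) Let $J$ be prime. By Proposition \ref{loewy}, $V_{0}^{k}/J$ has a
simple submodule $I'/J$. It is isomorphic to $L_{\lambda}^{k}$ for some
$\lambda\in P^{+}\cap W_{k}\cdot0$. Its annihilator $I$ contains $J$ and
satisfies $II'\subset J$, so $I=J$. The last assertion follows from Lemma
\ref{voa}(ii).

(iii) In view of (i), (ii), Lemma \ref{voa}(ii) and (C1), we have only to
find the cells that contain some $w(\lambda)$. The ideal $\Ann L_{0}^{k}$
is the unique maximal ideal of $V_{0}^{k}$. So (i) gives
$w(\lambda)\leq_{LR}w(0)$ for all $\lambda\in P$. In particular,
\[w_{\xi_{0}}=w(\xi_{0})\leq_{LR}w(0)\leq_{L}w_{\xi_{0}}.\]
Thus $w(0)\in\bc_{k}$, and every cell that occurs lies below $\bc_{k}$.

Conversely, let $x\in\bc\leq_{LR}\bc_{k}$, and take $x',x''\in\bc$ as in
(C3). The element $C_{x''}$ occurs in some $C_{u}C_{w_{\xi_{0}}}C_{u'}$,
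so $C_{x}$ occurs in $C_{x'}C_{u}C_{w_{\xi_{0}}}C_{u'}$. Hence some
$C_{y}$ occurring in $C_{x'}C_{u}C_{w_{\xi_{0}}}$ satisfies
$x\leq_{R}y\leq_{R}x'$. Then $y\in\bc$ and $y\leq_{L}w_{\xi_{0}}$, that
is, $y=w(y\cdot\xi_{0})$. $\qed$

\subsection{Arbitrary ideals.}
Denote by $\sqrt{I}$ the intersection of the prime ideals containing $I$,
and define powers of an ideal by $J^{n+1}=JJ^{n}$. The ``if'' part of
(iii) below is the theorem of Frenkel and Malikov.

\begin{corollary}
\label{lattice}
Let $\lambda\in P^{+}$, and let $\bc$ be the two-sided cell of
$w(\lambda)$.

(i) Every ideal $I$ contains $(\sqrt{I})^{|\Delta_{+}|+1}$.

(ii) $IV_{\lambda}^{k}\neq V_{\lambda}^{k}$ if and only if
$I\subset J_{\bc}$.

(iii) Suppose that $0$ is regular dominant at level $k$. The map
$I\mapsto IV_{\lambda}^{k}$ is an isomorphism from the ideal lattice of
$V_{0}^{k}$ to the submodule lattice of $V_{\lambda}^{k}$ if and only if
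$\lambda$ is regular dominant.
\end{corollary}

{\bf Proof.} (i) By Lemma \ref{voa}(ii), $\sqrt{I}$ annihilates every
simple subquotient of $V_{0}^{k}/I$. Now use Proposition \ref{loewy}.

(ii) The only simple quotient of $V_{\lambda}^{k}$ is $L_{\lambda}^{k}$.

(iii) Let $\lambda$ be regular dominant. Then
$\Ton:\co_{k'}^{0}\rightarrow\co_{k}^{\lambda}$ is an equivalence. It
takes $V_{0}^{k'}$, the quotient of $M(1)$ by the $M(s)$ with
$s\in S\cap W$, to $V_{\lambda}^{k}$. By Lemma \ref{flat}, an ideal
$J\subset V_{0}^{k'}$ annihilates $M$ if and only if $J^{\flat}$
annihilates $\Ton M$. So $\Ton$ takes the submodule $J=JV_{0}^{k'}$ to
$J^{\flat}V_{\lambda}^{k}$, and $J\mapsto J^{\flat}V_{\lambda}^{k}$ is a
lattice isomorphism. The case $\lambda=0$ shows that $J\mapsto J^{\flat}$
is one as well, and the assertion follows.

If $\lambda$ is not regular dominant, then $w(\lambda)\neq1$, whereas
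$\bc_{k}=\{1\}$. By (ii), the maximal ideal and the unit ideal have the
same image. $\qed$

\bigskip

{\em Remarks.}

(i) Two-sided cells are in bijection with nilpotent orbits \cite{lus1},
and $\leq_{LR}$ corresponds to inclusion of closures \cite{bez}. Let
$\gtg$ be simply laced and $\kappa=p/q$ in lowest terms. The action of
$W_{k}$ on $P$ depends only on $p$. By \cite{syz}, \S4, the orbit of
$\bc_{k}$ has closure $\{e:(\ad e)^{2p}=0\}$. So the prime ideals of
$V_{0}^{k}$ correspond to the orbits in this variety. For
$\mathfrak{sl}_{n}$ one gets the partitions mentioned in the introduction,
with the dominance order.

(ii) By Theorem \ref{main}(iii), the ideals $I=\sqrt{I}$ correspond to the
subsets of $\{\bc\leq_{LR}\bc_{k}\}$ that are closed upwards. By Corollary
\ref{lattice}(i), any other ideal lies between one of these and a fixed
power of it.

\section{which highest weight modules descend to the simple vertex
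algebra?}

\subsection{ }
Put
\[a_{k}=\#\{\alpha\in\Delta_{+}:\;(\rho,\alpha)\in\kappa\nz\}.\]

\begin{theorem}
\label{simplevoa}
Let $k+h^{\vee}\in\nq_{>0}$.

(i) For $\lambda\in P$, the module $L_{\lambda}^{k}$ is a module over the
VOA $L_{0}^{k}$ if and only if $\ba(w(\lambda))=a_{k}$.

(ii) Every dominant $\eta\in P$ satisfies $\ell(w_{\eta})\geq a_{k}$. If
the inequality is strict, the block $\co_{k}^{\eta}$ contains no simple
$L_{0}^{k}$-module. If equality holds, as it does for $\eta=\xi_{0}$, then
$y\mapsto L_{y\cdot\eta}^{k}$ is a bijection from the left cell of
$w_{\eta}$ to the set of simple $L_{0}^{k}$-modules in $\co_{k}^{\eta}$.
\end{theorem}

{\bf Proof.} The length of $w_{\xi_{0}}$ is the number of reflections of
$W_{k}$ that fix $\xi_{0}$, and hence the number of those that fix $0$.
The reflection in $\alpha+n\delta$ fixes $0$ when
$(\rho,\alpha)+n\kappa=0$, and it then belongs to $W_{k}$. So
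$\ell(w_{\xi_{0}})=a_{k}$, and by (C2) this is the value of $\ba$ on
$\bc_{k}$.

By Theorem \ref{main}, $L_{\lambda}^{k}$ is annihilated by the maximal
ideal if and only if $w(\lambda)\in\bc_{k}$. If $\eta$ is the dominant
weight in the orbit of $\lambda$, the same theorem gives
\[w(\lambda)\leq_{L}w_{\eta}\leq_{LR}w_{\xi_{0}}.\]
By (C2), $\ba(w(\lambda))\geq\ell(w_{\eta})\geq a_{k}$, and
$w(\lambda)\in\bc_{k}$ exactly when both inequalities are equalities. The
first is an equality exactly when $w(\lambda)\sim_{L}w_{\eta}$. Finally,
each $y\sim_{L}w_{\eta}$ is the longest in $yW_{\eta}$, so
$y=w(y\cdot\eta)$. $\qed$

\bigskip

{\em Remarks.}

(i) The case $\eta=\xi_{0}$ is the parametrization of simple modules
conjectured in \cite{syz}. No condition on the type of $\gtg$, on the
denominator of $k$ or on the nilpotent orbit is needed for it.

(ii) If $0$ is regular dominant, then $a_{k}=0$, and one gets exactly the
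regular dominant weights. This agrees with \cite{fm1,ar}.

(iii) For $\gtg$ of type $D_{4}$ and $k=-2$ one has $a_{k}=1$, and
$w_{\xi_{0}}$ is the reflection $s$ of the central node. Its left cell
consists of $s$ and the four elements $s's$, $s'\in S\setminus\{s\}$.
These give the five simple modules listed in \cite{am}.

\end{document}
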